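\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\bs}{\overline{\sigma}}
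\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}

\title{Generic cusp forms with Zariski dense parameter have multiplicity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} Let $G$ be a split semisimple group over a global function field whose characteristic does not divide the order of the Weyl group. For any Langlands parameter with Zariski dense image and arbitrary ramification, we show that the corresponding space of cusp forms contains at most one representation which is generic for given local Whittaker data, counted with multiplicity. This extends to all levels a multiplicity one theorem which Gaitsgory and Raskin obtained for everywhere unramified forms.

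\tableofcontents

\section{Introduction}
We first describe the result for forms ramified at a single place. The general statements are in section \ref{sec-main}.

\subsection{The setting with one ramified place}
Let $F$ be the function field of a smooth projective curve over a finite field of characteristic $p$, and let $\A$ be its ring of ad\`eles. Let $G$ be a split semisimple group, with Weyl group $W$ and dual group $\hG$. Let $\ell\ne p$ be a prime. Using the cohomology of stacks of shtukas, V.~Lafforgue \cite{VL} decomposed the space of cusp forms as a representation of $G(\A)$:
$$\cA=\bigoplus_{\sigma}\cA_\sigma,\qquad \sigma:\Gal(\overline F/F)\to\hG(\Qlb).$$
The construction gives no information on the size of $\cA_\sigma$. We study this size when $\sigma$ is \emph{dense}, meaning that its image is Zariski dense in $\hG$.

\subsection{Whittaker coinvariants}
Fix a place $x$ and put $K^x=\prod_{v\ne x}G(\cO_v)$. Let $U$ be a maximal unipotent subgroup of $G$ and $\psi$ a generic character of $U(F_x)$. We write $\Wh_\psi$ for the functor of $(U(F_x),\psi)$-coinvariants. The dimension of $\Wh_\psi(\cA_\sigma^{K^x})$ is the number of $\psi$-generic constituents of the $G(F_x)$-module $\cA_\sigma^{K^x}$, counted with multiplicity.

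\subsection{Main result (one ramified place)}
\begin{thm}\label{thm-intro}
Suppose that $p\nmid|W|$. For every dense parameter $\sigma$ we have
$$\dim\Wh_\psi(\cA_\sigma^{K^x})\le1.$$
\end{thm}

There is no restriction on the ramification at $x$. It may be wild, and the monodromy operator may be arbitrary.

\subsection{Remarks}
\begin{rque}
The conjectures of Arthur and Shahidi predict this bound. For dense $\sigma$, the space $\cA_\sigma$ should be the tensor product of the local $L$-packets, and each packet should contain one generic member. The theorem includes both the uniqueness of that member and the fact that its automorphic multiplicity is one. Only local genericity is required.
\end{rque}

\begin{rque}
For $\mathrm{GL}_n$, multiplicity one holds because a cusp form is the sum of its Whittaker series. No such expansion is available for a general group, and multiplicities larger than one occur already for $\mathrm{SL}_n$ (see \cite{Bl} for number fields).
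\end{rque}

\begin{rque}
For everywhere unramified forms, the bound is a consequence of the geometric Langlands equivalence \cite{GR}. We reduce to that case by two operations, neither of which can decrease the number of generic constituents. The first is a congruence modulo $\ell$, which changes the unipotent monodromy at chosen places. The second is a cyclic base change, which removes the finite part of the monodromy. We use no geometric Langlands equivalence with level structure.
\end{rque}

\begin{rque}
We prove an upper bound only. The existence of cusp forms with a given parameter is not considered here. Nor are non-dense parameters, or the multiplicities of non-generic representations.
\end{rque}

\subsection{Structure of this paper}
The main results are Theorems \ref{thm-main} and \ref{thm-smo}. Section \ref{sec-cong} studies congruences and settles the case of unipotent ramification which is trivial modulo $\ell$. Section \ref{sec-bc} studies base change, and section \ref{sec-general} combines the two. The appendix contains a computation of cycles used in section \ref{sec-cong}.

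\section{Notations and main theorems}\label{sec-main}

\subsection{Reminder on cusp forms and parameters}
\subsubsection{}
For a place $v$ of $F$ we use the notations $F_v,\cO_v,k_v$ and $q_v=|k_v|$. For a finite set of places $S$, put $F_S=\prod_{v\in S}F_v$ and $K^S=\prod_{v\notin S}G(\cO_v)$. Let $\Gamma_{F,S}$ be the quotient of $\Gamma_F=\Gal(\overline F/F)$ unramified outside $S$.

We view $G$ as a pinned group over $\F_p$, with Borel subgroup $B=TU$, opposite Borel subgroup $B^-$, and Lie algebras $\g,\mathfrak u,\mathfrak b^-$. Put $d=\dim G$. We assume throughout that $p\nmid|W|$.

\subsubsection{}
The space $\cA$ of smooth cuspidal functions $G(F)\backslash G(\A)\to\Qlb$ is an admissible semisimple representation, defined over $\Q$. We identify $\Qlb$ with $\mathbb C$ when convenient. If $\pi\subset\cA_\sigma$ is irreducible, then the semisimplification of $\sigma$ at $v$ is the Genestier--Lafforgue parameter of $\pi_v$. This local parameter is compatible with parabolic induction and with class field theory \cite{GL}. It equals the Fargues--Scholze parameter \cite{LH}.

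A semisimple parameter which has the same Satake parameters as a dense $\sigma$, at a set of places of density one, is conjugate to $\sigma$ \cite[Proposition 6.4]{BHKT}. So for dense $\sigma$, the space $\cA_\sigma$ is an eigenspace of the unramified Hecke operators.

\subsubsection{}
A character $\psi$ of $U(F_S)$ is \emph{generic} if at each $v\in S$ it is non-trivial exactly on the simple root subgroups. The group $T_{\mathrm{ad}}(F_S)$ permutes the generic characters transitively. We call $\psi_v$ \emph{unramified} (resp.\ \emph{of depth zero}) if its conductor on each simple root subgroup is $\cO_v$ (resp.\ the maximal ideal). The functor $\Wh_\psi$ is exact, and its value on an irreducible representation has dimension at most one. We put
$$m(\sigma,S,\psi)=\dim\Wh_\psi(\cA_\sigma^{K^S})\in\Z_{\ge0}\cup\{\infty\}.$$

\subsection{Reminder on three geometric results}

\begin{thm}[Gaitsgory--Raskin]\label{thm-GR}
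If $\sigma$ is dense, then $\dim\cA_\sigma^{K^\emptyset}\le1$.
\end{thm}

Indeed \cite[Corollary 1.5.6]{GR} identifies the compactly supported unramified functions with the sections of the dualizing sheaf on a union of components of the stack of Weil local systems. A dense parameter is an isolated smooth point of that stack. See \cite[\S0.1.11 and Corollary 2.5.5]{GLR} for a more general statement. The conditions on the characteristic in these papers are those of \cite[\S14.4.1, \S D.1.1]{AGK}, and they hold when $p\nmid|W|$.

For a set $J$ of simple roots, let $P_J\supset B$ be the parabolic subgroup whose Levi has simple roots $J$, and let $W_J$ be the Weyl group of this Levi. Let $\widehat P_J=\hL_J\hU_J$ be the dual parabolic subgroup.

\begin{thm}[Salmon \cite{Sa}]\label{thm-Sa}
Suppose that $\cA_\sigma$ has a non-zero vector fixed by the preimage of $P_J(k_v)$ in $G(\cO_v)$. Then $\sigma$ is tame at $v$, and it sends a generator of tame inertia to a unipotent element whose conjugacy class has dimension at most $2\dim\hU_J$.
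\end{thm}

Salmon shows that this element lies in the closure of the class attached to the two-sided cell of the longest element of $W_J$. That class has dimension $2\dim\hU_J$ by \cite{Lu}.

\begin{thm}[Cotner--Feng \cite{CF}]\label{thm-CF}
Let $\tau$ be an irreducible supercuspidal representation of a Levi subgroup of $G(F_v)$. If the parameter of $\tau$ is unramified, then $\tau$ is unipotent. That is, it has depth zero and comes from a cuspidal unipotent representation of a parahoric quotient.
\end{thm}

Since $p\nmid|W|$, the representation $\tau$ arises from Yu's construction. Cotner and Feng show that its parameter is given on inertia by Kaletha's recipe, extended to singular representations. In positive depth this recipe is non-trivial on wild inertia. In depth zero it gives the semisimple class which indexes the Lusztig series, a case first proved by Eteve \cite{Et}.

\subsection{Main statements}

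\begin{thm}\label{thm-main}
For every dense parameter $\sigma$, every finite set of places $S$ and every generic character $\psi$ of $U(F_S)$, we have $m(\sigma,S,\psi)\le1$.
\end{thm}

\begin{thm}\label{thm-smo}
Let $\sigma$ be dense, and let $\pi\subset\cA_\sigma$ and $\pi'\subset\cA$ be irreducible subrepresentations. Suppose that $\pi_v\simeq\pi'_v$ for almost all $v$, and that for each $v$ the representations $\pi_v$ and $\pi'_v$ are generic for a common character $\psi_v$. Then $\pi=\pi'$ as spaces of functions. In particular, if $\pi\subset\cA_\sigma$ is generic at every place, then
$$\dim\Hom_{G(\A)}(\pi,\cA)=1.$$
\end{thm}

The second theorem follows from the first. Indeed $\pi'\subset\cA_\sigma$, and $\pi\ne\pi'$ would give $m(\sigma,S,\psi)\ge2$ for large $S$.

\subsection{Motivation and relation with the literature}
\subsubsection{}
Eteve and Xue \cite{EX} proved that nearby cycles commute with proper direct image on stacks of shtukas, with a view to a strong form of local-global compatibility. The aim of that program is to describe $\cA_\sigma$ in terms of local data (see \cite{Zhu}). Theorem \ref{thm-main} is the uniqueness statement which such a description would imply for dense $\sigma$. The commutation of nearby cycles enters our proof through its parahoric case, on which Theorem \ref{thm-Sa} rests.

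\subsubsection{}
Multiplicity one is due to Shalika and Piatetski-Shapiro for $\mathrm{GL}_n$, and Arthur computed the multiplicities for quasi-split classical groups over number fields. For general $G$ over function fields, the results of \cite{GR,GLR} concern everywhere unramified forms. The decomposition announced in \cite{OAI} allows any level, but does not bound multiplicities. For ramified forms on groups such as $E_7$ or $E_8$, we know of no earlier result beyond rigid examples on the projective line.

\subsubsection{}
Several ideas in the proof are borrowed. The use of patching to control multiplicities is due to Diamond \cite{Di} and Fujiwara, and we follow \cite{BHKT,Ki}. Section \ref{sec-cong} is a form of Taylor's Ihara avoidance \cite{Ta}, written with cycles as Shotton \cite{Sh} did for $\mathrm{GL}_n$. The cycles in the appendix are modelled on the coherent Springer sheaf \cite{BCHN}. Base change was combined with congruences by Skinner and Wiles \cite{SW}. The use of Steinberg places in the trace formula is due to Kottwitz and Labesse \cite{Ko2,La}. Our idempotents are a variant of Rodier's \cite{Ro}.

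Reductions of the Langlands correspondence by cyclic descent appear in \cite{Ra,Ha,BHT}. As explained in \cite{Ha}, unknown multiplicities are an obstacle to that method. Here we extract only an inequality from the trace formula.

\subsection{Reduction to the simply connected case}
Let $G_{\mathrm{sc}}\to G$ be the simply connected cover, and $\sigma_{\mathrm{ad}}$ the image of $\sigma$ in the adjoint group of $\hG$. Pullback of functions sends $\cA_\sigma$ to the space $\cA_{\sigma_{\mathrm{ad}}}$ for $G_{\mathrm{sc}}$. We claim that it is injective.

Suppose that $\phi\in\cA_\sigma^K$ pulls back to zero, where $K$ is open and compact. Then $\sum_\chi\chi\phi=0$, where $\chi$ runs over the characters of the finite abelian group $G(\A)/G(F)G_{\mathrm{sc}}(\A)K$. By class field theory these are characters $\Gamma_F\to Z(\hG)$, and $\chi\phi$ has the Satake parameters of $\chi\sigma$. For central $z\ne1$, the elements $g$ and $zg$ have the same image in $\hG/\!/\hG$ only on a proper closed subset of $\hG$. So for $\chi\ne1$, density and Chebotarev's theorem show that $\chi\sigma$ and $\sigma$ have different Satake parameters at infinitely many places. Hence $\phi=0$.

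By exactness of $\Wh_\psi$, it suffices to prove Theorem \ref{thm-main} for $G_{\mathrm{sc}}$. For a product of groups, $\cA_\sigma$ is a tensor product.

\begin{center}
\textbf{In the rest of the paper $G$ is almost simple and simply connected.}
\end{center}

Thus $\hG$ is simple and adjoint. A number is called \emph{large} if it exceeds a constant depending only on the root system.

\subsection{First properties of dense parameters}
Let $\sigma$ be dense and unramified outside $S$. Then $\Ad\sigma$ is geometrically irreducible, and it is pure of weight $0$ by \cite{LL}. By \cite{De}, its geometric $H^1$ has weights $\ge1$ and its inertia invariants have weights $\le0$. Hence
\begin{equation}\label{eq-pure}
H^1(\Gamma_{F,S},\Ad\sigma)=0,\qquad H^2(F_v,\Ad\sigma)=0\quad\text{for all }v.
\end{equation}

We write $\St$ for the Steinberg representation of $G(F_v)$, and $\st$ for that of $G(k_v)$. We say that $\sigma$ is \emph{unipotent at $v$} if the image of inertia is unipotent. We say that it is \emph{regular at $v$} if moreover this image contains a regular unipotent element.

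\begin{lem}\label{lem-local}
Let $\sigma$ be dense and unipotent at $v$. Let $\pi\subset\cA_\sigma$ be irreducible.
\begin{enumerate}
\item All parahoric restrictions of $\pi_v$ are sums of unipotent representations. If $\pi_v$ is generic, it has an Iwahori-fixed vector.
\item If $\psi_v$ has depth zero, then $\dim\Wh_{\psi_v}(\pi_v)=\dim\Hom_{G(\cO_v)}(\st,\pi_v)$.
\item If $\sigma$ is regular at $v$, then $\pi_v$ is $\psi_v$-generic if and only if $\pi_v\simeq\St$.
\item If $\sigma$ and $\psi_v$ are unramified at $v$, then $\pi_v$ is $\psi_v$-generic if and only if $\pi_v^{G(\cO_v)}\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Theorem \ref{thm-CF} the cuspidal support $\tau$ of $\pi_v$ is unipotent. The first assertion then follows from the theory of depth zero types. If $\pi_v$ is generic, so is $\tau$. By Mackey's formula and cuspidality, $\tau$ then comes from a generic representation of a finite reductive group. The only generic unipotent representation is the Steinberg representation, and it is cuspidal only for a torus.

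(2) Both sides vanish unless $\pi_v$ has an Iwahori-fixed vector. Let $I^+\subset G(\cO_v)$ be the preimage of $U(k_v)$. By (1), the right hand side is $\dim\pi_v^{I^+,\psi_v}$. The natural map $\Pi^{I^+,\psi_v}\to\Wh_{\psi_v}(\Pi)$ is an isomorphism of lines when $\Pi$ is an unramified principal series, because the source is spanned by a function supported on $B(F_v)w_0U(\cO_v)$. Both functors are exact, and $\pi_v$ is both a subrepresentation and a quotient of such principal series. So the map is bijective for $\pi_v$.

(3) The cuspidal support of an Iwahori-spherical $\pi_v$ is that of $\St$, and $\St$ is the generic constituent of the corresponding principal series.

(4) By purity the relevant principal series is unitary. Its $\psi_v$-generic constituent is the spherical one, by the Casselman--Shalika formula.
\end{proof}

Let $K$ be an open compact subgroup, and $C_c(K)$ the space of finitely supported functions on $G(F)\backslash G(\A)/K$. For a set $\mathcal S$ of places at which $K$ is $G(\cO_v)$, let $\mathbb T_{\mathcal S}$ be the algebra of spherical Hecke operators at $\mathcal S$.

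\begin{lem}\label{lem-Eis}
\begin{enumerate}
\item Suppose that $\mathcal S$ contains, up to a set of density zero, the places which split in some finite Galois extension $F_1/F$. If $\sigma$ is dense, then some $h\in\mathbb T_{\mathcal S}$ acts on $C_c(K)$ as the orthogonal projector onto $\cA_\sigma^K$.
\item Take coefficients in an $\ell$-adic ring of integers $\cO$, and let $\mathcal S$ contain almost all places. Let $\mathfrak m\subset\mathbb T_{\mathcal S}$ be the maximal ideal attached to a residual parameter $\bs$ with $\Ad\bs$ absolutely irreducible. Then $C_{\mathrm{cusp}}(K)_{\mathfrak m}$ is a direct summand of $C_c(K)$, compatibly with all Hecke operators of level $K$.
\end{enumerate}
\end{lem}

\begin{proof}
The orthogonal complement of the cusp forms is topologically spanned by pseudo-Eisenstein series \cite[II.2]{MW}. At level $K$ they come from finitely many families. Each family consists of the unramified twists of a cuspidal representation of a proper Levi subgroup $M$, with central character of finite order. After enlarging $\cO$, the algebra $\mathbb T_{\mathcal S}$ acts on the family through a homomorphism to $\cO[Z(\widehat M)^\circ]$. This homomorphism is finite, since its restriction to the Hecke algebra of one place is finite.

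So a prime ideal containing its kernel comes from a point of $Z(\widehat M)^\circ$. By \cite{VL} for $M$, it is attached to a parameter with values in $\widehat M$, for which $\hg$ is reducible. By the theorems of Chebotarev and Brauer--Nesbitt, neither $\mathfrak m$ nor the ideal of $\sigma$ is of this kind. Hence there is $h$, outside the ideal in question, which kills the orthogonal complement of the cusp forms.

For (2), the required retraction is $h$, followed by the projection to $C_{\mathrm{cusp}}(K)_{\mathfrak m}$, followed by $h^{-1}$. For (1), it remains to separate $\sigma$ from the finitely many other cuspidal parameters of level $K$. A parameter with the same eigenvalues on $\mathcal S$ is conjugate to $\sigma$ on $\Gamma_{F_1}$. It is then conjugate to $\sigma$ on $\Gamma_F$, because $\sigma(\Gamma_{F_1})$ has trivial centralizer.
\end{proof}

\section{Case of residually trivial ramification}\label{sec-cong}

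In this section we show that the unipotent monodromy can be changed at will, without changing the multiplicity, at places where the residual parameter is trivial.

\subsection{Statement}
Let $\hG(\F_\ell)^+$ be the image of $\hG_{\mathrm{sc}}(\F_\ell)$ in $\hG(\F_\ell)$.

\begin{defi}
A homomorphism $\bs:\Gamma_F\to\hG(\F_\ell)$ is \emph{big} if $\ell$ is large, the image contains $\hG(\F_\ell)^+$, and $[F(\mu_\ell):F]>d$.
\end{defi}

Let $\bs$ be big. The group $\hG(\F_\ell)^+$ is simple, so it lies in the geometric monodromy group. It acts absolutely irreducibly on $\hg$. Every lift of $\bs$ to $\overline\Z_\ell$ is dense: its image is infinite by Jordan's theorem, and the Lie algebra of its Zariski closure is a subrepresentation of $\hg$. Moreover $G(F)$ has no element of order $\ell$, since such an element would have a primitive $\ell$-th root of unity as an eigenvalue on $\g$.

Let $\cO$ be the ring of integers of a finite extension $E/\Q_\ell$, which we enlarge when needed. Let $\varpi$ be a uniformizer and $k$ the residue field. Let $R_v$ be the framed deformation ring of $\bs$ at $v$, with no local condition. It is reduced and a flat complete intersection of relative dimension $d$ over $\cO$ \cite{DHKM}.

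We fix the following data:
\begin{itemize}
\item a finite set $S$ outside which $\bs$ is unramified, such that $R_v/\varpi$ is reduced for $v\in S$;
\item the idempotent $e$ of a character of an open pro-$p$ subgroup of $G(F_S)$;
\item a non-empty finite set $V$, disjoint from $S$, such that for $v\in V$ we have $q_v\equiv1\pmod\ell$ and $\bs$ is trivial on the decomposition group.
\end{itemize}
In this section a \emph{lift} is a lift of $\bs$ to $\overline\Z_\ell$ which is unramified outside $S\cup V$. For a lift $\rho$ and a representation $\tau$ of $G_V=\prod_{v\in V}G(k_v)$, put
$$n(\rho,\tau)=\dim\Hom_{\prod_{v\in V}G(\cO_v)}\big(\tau,\ e\,\cA_\rho^{K^{S\cup V}}\big).$$

\begin{prop}\label{prop-cong}
\begin{enumerate}
\item If $\rho$ is unramified at $V$, then $n(\rho,\st)=n(\rho,\mathbf1)$.
\item Let $\rho$ be a lift which is unipotent at $V$, with $n(\rho,\st)>0$. For any unipotent classes $(O_v)_{v\in V}$, there is a lift $\rho'$ which sends a generator of tame inertia at each $v\in V$ into $O_v$, and such that $n(\rho',\st)=n(\rho,\st)$.
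\end{enumerate}
\end{prop}

\begin{corol}\label{cor-unip}
Suppose that $S=\emptyset$. If $\rho$ is a lift which is unipotent at $V$, and $\psi$ has depth zero at $V$, then $m(\rho,V,\psi)\le1$.
\end{corol}

\begin{proof}
By Lemma \ref{lem-local}(2) we have $m(\rho,V,\psi)=n(\rho,\st)$. If this number is non-zero, the proposition shows that it equals $\dim\cA_{\rho'}^{K^\emptyset}$ for an everywhere unramified lift $\rho'$. Apply Theorem \ref{thm-GR}.
\end{proof}

\subsection{The local rings at $V$}\label{subsec-tame}
For $v\in V$, the ring $R_v$ classifies pairs $(\Phi,\Sigma)$ in $\hG$, congruent to $(1,1)$, with $\Phi\Sigma\Phi^{-1}=\Sigma^{q_v}$. The \emph{type} of an irreducible component $C$ is the conjugacy class of $\Sigma$ at its generic point. We write $\overline C$ for the cycle of its special fiber.

Fix a primitive $\ell$-th root of unity $\zeta$. Let $\mu_J\in X^*(T)=X_*(\hT)$ be the sum of the fundamental weights outside $J$, and put $s_J=\mu_J(\zeta)$. The centralizer of $s_J$ in $\hG_E$ is $\hL_J$. The following result is proved in the appendix.

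\begin{prop}\label{prop-tame}
\begin{enumerate}
\item Let $O$ be the class of $s_Ju$, with $u\in\hL_J$ unipotent. Then $R_v$ has exactly one component $C_O$ of type $O$. On $C_O$ we have $\rk(\Ad\Sigma-1)\le\dim O$, with equality at some point of the special fiber.
\item The cycles $\overline C_O$, for $O$ unipotent, are linearly independent.
\item There are integers $a_J(O)$, indexed by the unipotent classes, such that
$$\overline C_{s_J}=\sum_Oa_J(O)\,\overline C_O,\qquad a_J(\{1\})=|W/W_J|,\qquad\sum_J(-1)^{|J|}a_J(O)=1.$$
\end{enumerate}
\end{prop}

\subsection{Patching}
Put $R^{\mathrm{loc}}=\widehat\bigotimes_{v\in S\cup V}R_v$. We take $E$ so big that the components of all $R_v$ and $R_v/\varpi$ are geometrically irreducible. The components of $R^{\mathrm{loc}}$ and of its special fiber are then products of local components.

\begin{lem}\label{lem-patch}
There are a power series ring $R_\infty$ over $R^{\mathrm{loc}}$, and an exact functor $\tau\mapsto M_\infty(\tau)$ from $\cO$-free finite $\cO[G_V]$-modules to $\cO$-flat maximal Cohen--Macaulay $R_\infty$-modules, with the following properties.
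\begin{enumerate}
\item The module $M_\infty(\tau)/\varpi$ depends only on $\tau/\varpi$.
\item Each lift $\rho$ lies on a unique component $C(\rho)$ of $R_\infty$. Its type at $v\in V$ is the class of the monodromy of $\rho$. The generic rank of $M_\infty(\tau)$ on $C(\rho)$ is $n(\rho,\tau)$.
\item Every component in the support of $M_\infty(\tau)$ is of the form $C(\rho)$.
\end{enumerate}
\end{lem}

\begin{proof}
Step (1): the module. Let $R$ be the deformation ring of $\bs$ as a representation of $\Gamma_{F,S\cup V}$. Consider the $\cO$-valued cusp forms fixed by $e$, by $K^{S\cup V}$ and by the first congruence subgroups at $V$. Let $M$ be their localization at the maximal ideal of the excursion algebra attached to $\bs$. The localized excursion algebra is a quotient of $R$ \cite[\S\S4, 8]{BHKT}. By (\ref{eq-pure}), $R[1/\ell]$ acts semisimply on $M[1/\ell]$.

Step (2): auxiliary places. We have $\mu_\ell\not\subset F(\bs)$, since the abelian quotients of the image of $\bs$ have order at most $d$. So $\Gal(F(\bs,\mu_{\ell^n})/F)$ has a central element which acts on $\hg(1)$ by a non-trivial scalar, and its $H^1$ with values in $\hg(1)$ vanishes. A non-zero class $c\in H^1(\Gamma_{F,S\cup V},\hg_k(1))$ therefore restricts, over $F(\bs,\mu_{\ell^n})$, to a homomorphism whose image spans $\hg_k$. It follows that there is $g\in\Gamma_{F(\mu_{\ell^n})}$ such that $\bs(g)\in\hT(k)$ has centralizer $\hT$ and $c(g)\notin(g-1)\hg_k$.

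By Chebotarev's theorem we get, for each $n$, a set $Q$ of places of fixed cardinality with the following properties. For $v\in Q$, we have $q_v\equiv1\pmod{\ell^n}$ and the Frobenius is conjugate to such an element of $\hT(k)$. No non-zero class $c$ is trivial at all places of $Q$. Let $R_Q$ be the deformation ring with ramification allowed also at $Q$. By the Greenberg--Wiles formula, its version framed at $S\cup V$ is a quotient of
$$R_\infty=R^{\mathrm{loc}}[[x_1,\dots,x_b]],\qquad b=|Q|\dim T.$$

Step (3): auxiliary modules. At $v\in Q$ the universal deformation is conjugate into $\hT$ \cite[\S5]{BHKT}. So it defines a character $T(F_v)\to R_Q^\times$. Let $\Delta$ be the maximal $\ell$-quotient of $\prod_{v\in Q}T(k_v)$. Then $R_Q\otimes_{\cO[\Delta]}\cO=R$.

Define $M_Q$ as $M$, but take as level at $Q$ the kernel of the map from the Iwahori subgroup to $\Delta$. Then localize further, for the action of $T(F_Q)$ by Hecke operators \cite[\S7]{BHKT}, at the reduction of the above character. Since $G(F)$ has no $\ell$-torsion, the finitely supported functions of this level form a projective $\cO[G_V\times\Delta]$-module. By Lemma \ref{lem-Eis}(2), so does $M_Q$.

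After inverting $\ell$, the group $T(F_Q)$ acts on $M_Q$ through Jacquet modules of principal series with regular inducing character. By local-global compatibility, it acts through its character with values in $R_Q^\times$. The unramified principal series which occur are irreducible by Kato's criterion \cite{Ka}: their parameter has trivial stabilizer in $W$, and no root takes the value $q_v$ on it. Such a representation has one line of spherical vectors and one line of localized Iwahori-fixed vectors. Hence $(M_Q)_\Delta[1/\ell]\simeq M[1/\ell]$ as $R[G_V]$-modules. This semisimple module has only finitely many stable lattices up to isomorphism. Passing to a subsequence, we may assume that $(M_Q)_\Delta$ is a fixed lattice $M_0$.

Step (4): the limit. The usual patching argument \cite{Ki} gives a power series ring $S_\infty$ over $\cO$ in $b+d\,|S\cup V|$ variables, with augmentation ideal $\mathfrak a$. It also gives maps $S_\infty\to R_\infty\twoheadrightarrow R$ whose composite kills $\mathfrak a$, and an $R_\infty[G_V]$-module $M_\infty$. This module is finite projective over $S_\infty[G_V]$, and $M_\infty/\mathfrak a=M_0$. Put $M_\infty(\tau)=\Hom_{G_V}(\tau,M_\infty)$. It is free over $S_\infty$, and $\dim S_\infty=\dim R_\infty$, so it is maximal Cohen--Macaulay. Exactness and (1) follow from projectivity.

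By (\ref{eq-pure}), a lift $\rho$ is a regular point of $R_\infty$. So it lies on a unique component. The type is as stated, because the pairs $(\Phi,\Sigma)$ with $\Sigma$ in a given class form a variety of pure dimension $d$. The module $M_\infty(\tau)$ is free at the regular point $\rho$. Its fiber there is the fiber of the semisimple module $\Hom_{G_V}(\tau,M[1/\ell])$, which has dimension $n(\rho,\tau)$. This proves (2).

A component in the support is finite over $\Spec S_\infty$ and has the same dimension. So it has a point above $\mathfrak a$. This point lies in the support of $M_0[1/\ell]$, so it is a lift. This proves (3).
\end{proof}

\subsection{Proof of Proposition \ref{prop-cong}}
For $\mathbf J=(J_v)_{v\in V}$, put $\tau_{\mathbf J}=\bigotimes_v\Ind_{P_{J_v}(k_v)}^{G(k_v)}\mathbf1$.

Suppose that $\rho$ is unramified at $v\in V$. Its Satake parameter is unitary. It is also congruent to $1$, so its centralizer is connected. The corresponding principal series is therefore irreducible \cite{Ka}. So if $\rho$ is unramified at $V$, then
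\begin{equation}\label{eq-unr}
n(\rho,\st)=n(\rho,\mathbf1),\qquad n(\rho,\tau_{\mathbf J})=n(\rho,\mathbf1)\prod_v|W/W_{J_v}|.
\end{equation}
This proves (1).

By class field theory, $s_J$ corresponds to a character $\chi_J$ of $P_J(k_v)$ with values in $\mu_\ell$. Put $\tau'_{\mathbf J}=\bigotimes_v\Ind_{P_{J_v}(k_v)}^{G(k_v)}\chi_{J_v}$. Then
\begin{equation}\label{eq-cong}
M_\infty(\tau'_{\mathbf J})/\varpi\simeq M_\infty(\tau_{\mathbf J})/\varpi.
\end{equation}

We first determine the supports. By Lemma \ref{lem-patch} and Theorem \ref{thm-Sa}, a component in the support of $M_\infty(\tau_{\mathbf J})$ has at $v$ a unipotent type of dimension at most $2\dim\hU_{J_v}$. So on the support of (\ref{eq-cong}) we have $\rk(\Ad\Sigma_v-1)\le2\dim\hU_{J_v}$.

A representation containing the character $\chi_J$ of the Iwahori subgroup lies in a principal series induced from an extension of $\chi_J$. So a component in the support of $M_\infty(\tau'_{\mathbf J})$ has type $s_{J_v}u$ at $v$, with $u\in\hL_{J_v}$ unipotent. If $u\ne1$, this class has dimension greater than $2\dim\hU_{J_v}$. That is impossible by Proposition \ref{prop-tame}(1). Hence $u=1$.

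Now fix the component $C_S$ of $\widehat\bigotimes_{v\in S}R_v$ on which $\rho$ lies. Let $Z(\tau)$ be the coefficient of $C_S$ in the cycle of $M_\infty(\tau)$. It is a cycle on $\widehat\bigotimes_{v\in V}R_v$. We have shown that
$$Z(\tau'_{\mathbf J})=m_{\mathbf J}\prod_vC_{s_{J_v}}$$
for some integer $m_{\mathbf J}$. Since $R_v/\varpi$ is reduced for $v\in S$, the special fibers of distinct components at $S$ have no component in common. So (\ref{eq-cong}) implies that $Z(\tau_{\mathbf J})$ and $Z(\tau'_{\mathbf J})$ have the same reduction. By Proposition \ref{prop-tame}(2) and (3),
$$Z(\tau_{\mathbf J})=m_{\mathbf J}\prod_v\Big(\sum_Oa_{J_v}(O)\,C_O\Big).$$

Let $m$ be the coefficient of the unramified component in $Z(\mathbf1)$. By (\ref{eq-unr}) and Lemma \ref{lem-patch}(2) and (3), its coefficient in $Z(\tau_{\mathbf J})$ is $m\prod_v|W/W_{J_v}|$. Hence $m_{\mathbf J}=m$ for all $\mathbf J$. Finally $\st=\sum_J(-1)^{|J|}\Ind_{P_J(k_v)}^{G(k_v)}\mathbf1$ as a virtual representation, so
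$$Z(\st)=m\prod_v\Big(\sum_OC_O\Big).$$
Thus $n(\rho,\st)=m$. If $m>0$, every component $C_S\times\prod_vC_{O_v}$ lies in the support of $M_\infty(\st)$, with generic rank $m$. Lemma \ref{lem-patch} then provides $\rho'$. \qed

\section{Base change for Whittaker multiplicities}\label{sec-bc}

The goal of this section is the following result. The extension $F'/F$ in it may be wildly ramified.

\begin{prop}\label{prop-bc}
Let $\rho$ be a dense parameter which is regular at two places $v_1,v_2$, with $q_{v_1}$ large.
\begin{enumerate}
\item The number $m(\rho,S,\psi)$ is the same for all $(S,\psi)$ such that $\rho$ is unramified outside $S$. We denote it by $m(\rho)$.
\item If $F'/F$ is cyclic of prime degree and split at $v_1$ and $v_2$, then $m(\rho)\le m(\rho|_{\Gamma_{F'}})$.
\end{enumerate}
\end{prop}

\subsection{Matching of measures}
Let $F'/F$ be cyclic of degree $r$, where $r$ is prime or $1$. Let $\gamma$ generate its Galois group. Put $F'_v=F'\otimes_FF_v$, $G'=\mathrm{Res}_{F'/F}G$ and $\mathfrak c=G/\!/G$. The morphism
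$$\nu':G'\to\mathfrak c,\qquad\delta\mapsto[\delta\,\gamma(\delta)\cdots\gamma^{r-1}(\delta)]$$
is defined over $F$. It is invariant under the twisted conjugation $\delta\mapsto g^{-1}\delta\gamma(g)$. Let $\nu:G\to\mathfrak c$ be the quotient map. We view the elements of Hecke algebras as measures. We say that $f'_v$ on $G(F'_v)$ \emph{matches} $f_v$ on $G(F_v)$ if $\nu'_*f'_v=\nu_*f_v$.

\begin{lem}\label{lem-FL}
If $v$ splits, then $f_1\otimes\dots\otimes f_r$ matches $f_1*\dots*f_r$, for a suitable numbering of the places above $v$. If $v$ is inert and unramified, then the Haar probability measures of the groups of integral points match.
\end{lem}

\begin{proof}
The first assertion is clear. The second is proved as in \cite{Ko1}. Let $\mathcal G$ be the connected group over $k_v$ of $n$-jets of $G$. Let $\mathrm{Fr}$ be the Frobenius, and write $\gamma=\mathrm{Fr}^j$. By Lang's theorem, twisted classes correspond to $\mathcal G(\overline k_v)$-torsors with two commuting automorphisms, semilinear over $\mathrm{Fr}^r$ and $\mathrm{Fr}^j$. Since $r$ and $j$ are coprime, a change of basis of $\Z^2$ turns such a pair into an $\mathrm{Fr}$-semilinear automorphism and a linear one, which is the norm. We obtain an equivalence with the groupoid of conjugacy classes of $\mathcal G(k_v)$, compatible with the maps to jets of $\mathfrak c$. On both sides a class has probability $1/|\mathrm{Aut}|$.
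\end{proof}

\subsection{Idempotents which compute Whittaker coinvariants}
Fix a place $v$, a uniformizer $z$ of $F_v$, and a character $\psi_0$ of $F_v$ of conductor $\cO_v$. Let $\cO'$ be the ring of integers of $F'_v$, and put $\psi'_0=\psi_0\circ\tr$. Let $\xi\in\g^*$ be the sum of the coordinates along the simple roots. Together with $\psi'_0$, it defines a $\gamma$-invariant generic character $\psi'$ of $U(F'_v)$.

Choose a generator $\alpha$ of a normal basis of $F'_v/F_v$ with $\tr\alpha=1$. Put $L=\bigoplus_i\cO_v\gamma^i(\alpha)$, and fix $c\ge0$ with $z^cL^2\subset\cO'$. We use $L$ instead of $\cO'$ because it has no Galois cohomology.

\begin{lem}\label{lem-Rodier}
For $n\gg0$ there are $\gamma$-stable open pro-$p$ subgroups $H_n\lhd H_n^+$ of $G(F'_v)$, with abelian quotient, and a $\gamma$-invariant character $\theta_n$ of $H_n^+$, with the following properties.
\begin{enumerate}
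\item For every smooth representation $\Pi$, the maps $\Pi^{H_n^+,\theta_n}\to\Wh_{\psi'}(\Pi)$ are injective. Their images form an increasing exhaustive sequence.
\item Exactly $q_v^{c\dim U}$ of the extensions of $\theta_n|_{H_n}$ to $H_n^+$ are $\gamma$-invariant. Each of these is conjugate to $\theta_n$ by an element of $G(F_v)$ which normalizes $H_n^+$.
\item The idempotent of $(H_n,\theta_n)$ matches the idempotent obtained from the trivial extension $F_v/F_v$ with the same $c$ and $n$.
\end{enumerate}
\end{lem}

\begin{proof}
We use two consequences of $p\nmid|W|$. First, the pairing $\xi([X,Y])$ on $\mathfrak u\times\mathfrak b^-$ has no kernel in $\mathfrak u$. Indeed an invariant form identifies $\xi$ with a regular nilpotent element of $\mathfrak b^-$, whose centralizer lies in $\mathfrak b^-$. Second, there is an equivariant morphism $\lambda:G\to\g$ with $\lambda(1)=0$ and $d\lambda_1=\mathrm{id}$ \cite[\S9.3]{BR}. Let $\epsilon$ be its formal inverse.

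Construction. Let $L^*$ be the dual of $L$ for the trace form. Put
$$\Lambda=z^nL\subset\Lambda^+=z^{n-c}L^*,\qquad j=2n-c.$$
These lattices are dual to each other for the pairing $\psi'_0(z^{-j}xy)$. Their invariants under $\gamma$ are $z^n\cO_v$ and $z^{n-c}\cO_v$. Below, $C$ is a constant independent of $n$, and $n$ is much bigger than $C$. The group $\epsilon(z^{n-C}\g(\cO'))$ is abelian modulo $z^{2n-2C}$. So
$$H=\epsilon(\g\otimes\Lambda),\qquad H^+=\epsilon(\mathfrak u\otimes\Lambda^+\oplus\mathfrak b^-\otimes\Lambda)$$
are normal subgroups of it. They are the products of their intersections with $T$ and the root subgroups.

By the choice of $c$, the formula $\theta(\epsilon X)=\psi'_0(z^{-j}\xi(X))$ defines a character of $H$. Let $X,Y\in z^{n-C}\g(\cO')$. The commutator of $\epsilon Y$ and $\epsilon X$ lies in $H$, and it equals $\epsilon([Y,X])$ modulo $z^{3n-3C}$. Hence
\begin{equation}\label{eq-comm}
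\theta([\epsilon Y,\epsilon X])=\psi'_0\big(z^{-j}\xi([Y,X])\big).
\end{equation}
In particular $H^+$ fixes $\theta$.

Let $t\in T_{\mathrm{ad}}(F_v)$ act on the simple root subgroups by $z^{-j}$. The characters $\theta$ and $\psi'\circ\Ad t$ agree on $H\cap U$. So together they define a character of $H^+=(H^+\cap U)H$, which we still call $\theta$. We define $(H_n,H_n^+,\theta_n)$ by conjugating $(H,H^+,\theta)$ by $t$.

(1) We have $H_n^+=U_nB_n^-$, where the subgroups $U_n$ increase to $U(F'_v)$ and the subgroups $B_n^-$ decrease to $1$. The character $\theta_n$ is $\psi'$ on $U_n$ and is trivial on $B_n^-$. So averaging over $(U_{n+1},\psi')$ sends $\Pi^{H_n^+,\theta_n}$ to $\Pi^{H_{n+1}^+,\theta_{n+1}}$. By Jacquet's lemma, the colimit is $\Wh_{\psi'}(\Pi)$.

It remains to see that the transition maps are injective. The group $t^{-1}U_{n+1}t$ lies in $\epsilon(z^{n-C}\g(\cO'))$. By (\ref{eq-comm}) and the non-degeneracy on $\mathfrak u$, the stabilizer of $\theta|_H$ in this group is $H^+\cap U$. So for $0\ne w\in\Pi^{H_n^+,\theta_n}$, the translates of $w$ by representatives of $U_{n+1}/U_n$ lie in distinct eigenspaces of $H_n$. Their weighted average is non-zero.

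(2) The extensions of $\theta|_H$ to $H^+$ are indexed by the dual group $\mathfrak u^*\otimes\Lambda^+/\Lambda$ of $H^+/H$. Since $H^1(\langle\gamma\rangle,\Lambda)=0$, the invariant ones are indexed by $\mathfrak u^*\otimes z^{n-c}\cO_v/z^n\cO_v$. The map $\mathfrak b^-\to\mathfrak u^*$ is surjective. So by (\ref{eq-comm}), each of them is the conjugate of $\theta$ by $\epsilon Y$ for some $Y\in z^{n-c}\mathfrak b^-(\cO_v)$.

(3) Conjugation by $t$ does not affect matching, so we work with $(H,\theta)$. Let $(H^0,\theta^0)$ be the pair obtained from the trivial extension. For $X\in z^n\g(\cO_v)$, put $g(X)=\epsilon(\alpha X)\in H$. Consider the map
$$H\times z^n\g(\cO_v)\to H,\qquad(y,X)\mapsto y^{-1}g(X)\gamma(y).$$
Write it in the coordinates given by $\epsilon$ and by $\cO_v$-bases of the lattices. It is then given by restricted power series over $\cO_v$, congruent modulo $z$ to the linear map $(Y,X)\mapsto(\gamma-1)Y+\alpha X$. This linear map is surjective, since $L=(\gamma-1)L\oplus\cO_v\alpha$. By Hensel's lemma, our map sends the Haar probability measure to the Haar probability measure. As $\theta$ is a $\gamma$-invariant character, we obtain
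$$\nu'_*(\theta^{-1}dh)=(\nu'\circ g)_*\big(\psi_0(-z^{-j}\xi(X))\,dX\big).$$

Every element $y$ fixes $\lambda(y)$. So the elements $\epsilon(\gamma^i(\alpha)X)$ fix $X$, and they commute with each other. Their product $N(X)$ therefore lies in $G(F_v)$, and $\nu'\circ g=\nu\circ N$. Since $\tr\alpha=1$, the series $\lambda(N(X))$ equals $X$ plus terms of degree at least two in the $\gamma^i(\alpha)X$. So $N$ is a measure-preserving bijection from $z^n\g(\cO_v)$ to $H^0$. By the choice of $c$, we have $\theta^0(N(X))=\psi_0(z^{-j}\xi(X))$. This proves (3).
\end{proof}

\subsection{Functions at the Steinberg places}
Let $f^{\mathrm{EP}}=\sum_y(-1)^{\dim y}e_y$, where $y$ runs over the faces of an alcove and $e_y$ is the Haar probability measure of the parahoric subgroup $G_y$. Let $\pi$ be a non-trivial irreducible unitary representation. By Casselman's theorem \cite[Chapter XI]{BW}, the trace of $f^{\mathrm{EP}}$ on $\pi$ is $(-1)^{\dim T}$ if $\pi\simeq\St$, and is $0$ otherwise.

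The regular semisimple orbital integrals of $f^{\mathrm{EP}}$ vanish at non-elliptic elements. They are constant on each elliptic stable class \cite[\S2]{Ko2}. For regular elements the proof uses only the contractibility of the fixed set in the building, so it is valid in characteristic $p$.

\begin{lem}\label{lem-ell}
If $q_v$ is large, there is a measure $f^{\mathrm{ell}}$, supported on the elliptic regular semisimple elements, with the following property. It has the same trace as $f^{\mathrm{EP}}$ on every irreducible representation $\pi$ whose parahoric restrictions are unipotent.
\end{lem}

\begin{proof}
Let $w$ be an element of finite order of the affine Weyl group, and let $y$ be a facet fixed by $w$. Let $R_w$ be the unipotent Deligne--Lusztig character of $G_y/G_y^+$ attached to $w$, and put $a(w)=\langle\pi^{G_y^+},R_w\rangle$. This number does not depend on $y$, because the fixed set of $w$ is connected and $R_w$ is compatible with Harish-Chandra induction. Let $W_y$ be the stabilizer of $y$. Since $\mathbf1=|W_y|^{-1}\sum_{w\in W_y}R_w$, we get
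$$\tr\pi(f^{\mathrm{EP}})=\sum_{[w]}a(w)\sum_y(-1)^{\dim y}\frac{|[w]\cap W_y|}{|W_y|}.$$
The inner sum is the orbifold Euler characteristic of the fixed space of $w$ modulo the centralizer of $w$. This orbifold is a finite quotient of a compact torus. So the inner sum vanishes unless the fixed space is a vertex $y$.

In that case $w$ defines an elliptic unramified torus. As $q_v$ is large, its reduction has a rational point $s$ on which no root of $G$ is trivial. The coset $sG_y^+$ consists of elliptic regular elements. Its probability measure has trace $\tr(s\mid\pi^{G_y^+})$, which equals $a(w)$ by \cite[7.6]{DL}. We take the corresponding linear combination of these measures.
\end{proof}

\subsection{Comparison of the geometric sides}
The element $\gamma$ acts on functions by $\phi\mapsto\phi\circ\gamma^{-1}$. For $f'=\varphi\,dg$, the operator $R(f')\gamma$ has kernel $\sum_{\delta\in G'(F)}\varphi(x^{-1}\delta\gamma(y))$. Let $I'(f')$ be the integral of this kernel over the diagonal. Define $I(f)$ in the same way for $G$, without $\gamma$.

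\begin{lem}\label{lem-TF}
Let $f'=\otimes f'_v$ and $f=\otimes f_v$ match at every place. Suppose that $v_1,v_2$ split, that $f_{v_1}=f^{\mathrm{ell}}$ and that $f_{v_2}=f^{\mathrm{EP}}$. Suppose that $f'_{v_i}=f_{v_i}\otimes e_i^{\otimes(r-1)}$, where $e_i$ is the idempotent of an open compact subgroup under which $f_{v_i}$ is bi-invariant. Then both integrals converge absolutely, and $I'(f')=I(f)$.
\end{lem}

\begin{proof}
We group the elements $\delta$ according to $a=\nu'(\delta)\in\mathfrak c(F)$. Only finitely many $a$ occur, and they are regular semisimple and elliptic at $v_1$. The morphism $\nu'$ is smooth above such a point. Its fiber $Z$ is homogeneous under $G'$. The stabilizers are canonically isomorphic to the twist $T_a$ of $T$ by the fiber of $T\to\mathfrak c$ at $a$. So $T_a$ does not depend on $F'$.

Put $D=\Hom(H^1(F,X^*(T_a)),\Q/\Z)$. Tate--Nakayama duality gives an exact sequence
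$$H^1(F,T_a)\to\bigoplus_vH^1(F_v,T_a)\to D\to H^2(F,T_a)\to\bigoplus_vH^2(F_v,T_a).$$
If $T_a$ is anisotropic at $v$, then $H^1(F_v,T_a)\to D$ is surjective. Indeed the global and local groups $H^1$ of $X^*(T_a)$ are then the invariants of $X^*(T_a)\otimes\Q/\Z$, so the first injects into the second. Applying this to $v_1$, we see that the last map of the sequence is injective.

Suppose that $Z$ has a point over every $F_v$. Then the $T_a$-gerbe $[Z/G']$ is neutral. The group $G'$ has trivial $H^1$ over $F$ and over each $F_v$, by the theorems of Harder and Bruhat--Tits. So $Z(F)\ne\emptyset$. The rational orbits are indexed by $H^1(F,T_a)$, and the local orbits by $H^1(F_v,T_a)$. By Lang's theorem, $Z(\cO_v)$ is a single orbit for almost all $v$. So only finitely many rational orbits contribute. Since $T_a$ is anisotropic, we get absolute convergence.

The twisted orbital integrals at $v_2$ are orbital integrals of $f^{\mathrm{EP}}$. Either they all vanish, or they are all equal and $H^1(F_{v_2},T_a)\to D$ is surjective. In both cases the contribution of $a$ is
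\begin{equation}\label{eq-contrib}
\mathrm{vol}\big(T_a(F)\backslash T_a(\A)\big)\,\frac{|\ker^1(F,T_a)|}{|D|}\,\prod_vSO_v,
\end{equation}
where $SO_v$ is the sum of the orbital integrals over the orbits in $Z(F_v)$. The formula also holds if some $Z(F_v)$ is empty.

Fix $F$-rational volume forms $\omega_{G'},\omega_{T_a},\omega_{\mathfrak c}$, the first two being invariant. The invariant forms $\omega_{G'}/\omega_{T_a}$ and $\omega_{G'}/\nu'^*\omega_{\mathfrak c}$ on $Z$ differ by a constant $\beta\in F^\times$. So $SO_v$ is the product of three factors: the number $|\beta|_v$, the ratio of $|\omega_{T_a}|_v$ to the chosen Haar measure, and the value at $a$ of the locally constant density $\nu'_*f'_v/|\omega_{\mathfrak c}|_v$. By the product formula, (\ref{eq-contrib}) depends only on $a$ and on the measures $\nu'_*f'_v$. The same computation applies to $I(f)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-bc}}
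By Lemma \ref{lem-local}(4), adding a place to $S$, with an unramified character, does not change $m(\rho,S,\psi)$. So we may assume that $S$ contains the places ramified in $F'$. Write $S=S_0\sqcup\{v_1,v_2\}$ and $\rho'=\rho|_{\Gamma_{F'}}$. Let $S'$ be the set of places above $S$. Put
$$\Pi=\Hom(\St^{\otimes2},\cA_\rho^{K^S}),\qquad\Pi'=\Hom(\St^{\otimes2r},\cA_{\rho'}^{K^{S'}}),$$
where the Steinberg representations are placed above $v_1$ and $v_2$. These are admissible representations of $G(F_{S_0})$ and of $G'(F_{S_0})\rtimes\langle\gamma\rangle$. Here $\gamma$ permutes the Steinberg factors. By Lemma \ref{lem-local}(3), the two multiplicities to be compared are the dimensions of the Whittaker coinvariants of $\Pi$ and $\Pi'$.

We choose the test functions as follows. At $v_1$ and $v_2$ they are as in Lemma \ref{lem-TF}. At $S_0$ they are the idempotents of Lemma \ref{lem-Rodier}(3). At the other inert places they are the units.

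At the remaining split places, let $b:\mathbb T'\to\mathbb T$ be the surjection of spherical Hecke algebras given by convolution. The eigenvalue of $h\in\mathbb T'$ at $\rho'$ is the eigenvalue of $b(h)$ at $\rho$. By Lemma \ref{lem-Eis}(1) and its proof, there are $h_1,h_2\in\mathbb T'$, with eigenvalue $1$ at $\rho'$, such that $h_1$ projects onto $\cA_{\rho'}$ and $b(h_2)$ projects onto $\cA_\rho$, at the levels in question. We use $h_1h_2$ and $b(h_1h_2)$, which match by Lemma \ref{lem-FL}.

Then $I'(f')$ and $I(f)$ are the traces of $R(f')\gamma$ on $\cA_{\rho'}$ and of $R(f)$ on $\cA_\rho$. At $v_i$, only constituents of the form $\pi^{\otimes r}$ contribute to the twisted trace, and their local factor is $\tr\pi(f_{v_i})$. The representation $\pi$ is unitary, and it is non-trivial by strong approximation. By Lemmas \ref{lem-local}(1) and \ref{lem-ell}, only $\pi=\St$ contributes. So Lemma \ref{lem-TF} gives
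$$\dim\Pi^{H_n,\theta_n}=\tr\big(\gamma\mid\Pi'^{H_n,\theta_n}\big).$$

Decompose both spaces under $H_n^+$. Only the $\gamma$-invariant characters contribute to the trace. By Lemma \ref{lem-Rodier}(2) they all contribute equally, and their number is the same on both sides. Since $\gamma$ has finite order, we obtain
$$\dim\Pi^{H_n^+,\theta_n}=\tr\big(\gamma\mid\Pi'^{H_n^+,\theta_n}\big)\le\dim\Pi'^{H_n^+,\theta_n}\le\dim\Wh_{\psi'}(\Pi').$$
As $n\to\infty$, the left hand side tends to $\dim\Wh_\psi(\Pi)$, where $\psi$ is the character defined by $\psi_0$. This proves (2), once (1) is known.

For (1), take $r=1$, and let $f'$ be the conjugate of $f$ by an element of $T_{\mathrm{ad}}(F_{S_0})$. These measures match. The same argument shows that $\dim\Wh_\psi(\Pi)$ is constant on the $T_{\mathrm{ad}}(F_{S_0})$-orbit of $\psi$. This orbit contains all generic characters. \qed

\section{General case}\label{sec-general}

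We prove Theorem \ref{thm-main}. Suppose that $\sigma$ is dense and $m(\sigma,S,\psi)\ge2$.

\subsection{Choice of $\ell$}
Apply Lemma \ref{lem-Rodier}(1) to the trivial extension, and conjugate by $T_{\mathrm{ad}}(F_S)$. We get the idempotent $e$ of a character of an open pro-$p$ subgroup of $G(F_S)$ with two properties. We have $\dim e\cA_\sigma^{K^S}\ge2$, and $e\Pi$ injects into $\Wh_\psi(\Pi)$ for every smooth $\Pi$.

The Hecke eigenspace $\cA_\sigma$ is defined over $\overline\Q$. For each finite place $\lambda\nmid p$ of $\overline\Q$, it has a $\lambda$-adic parameter $\sigma_\lambda$. These parameters are all dense \cite[Theorem 6.5]{BHKT}, so we may replace $\sigma$ by any of them.

We claim that $\bs_\lambda$ is big for infinitely many $\ell$. Over a finite Galois extension $F_1$, the parameter $\sigma$ lifts to a dense parameter with values in $\hG_{\mathrm{sc}}$. By \cite[Theorem 6.5, Proposition 6.6]{BHKT}, this lift belongs to a compatible system which has, for infinitely many $\ell$, a member with image conjugate to $\hG_{\mathrm{sc}}(\Z_\ell)$. For such a member, $\sigma_\lambda(\Gamma_F)$ contains and normalizes the image of $\hG_{\mathrm{sc}}(\Z_\ell)$. So it lies in $\hG(\Z_\ell)$. The other conditions in the definition exclude finitely many $\ell$, and the claim follows.

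For $v\in S$, all $\sigma_\lambda$ are trivial on a fixed open subgroup of wild inertia, since the level bounds the depth \cite{GL}. So the rings $R_v$ are completed local rings of a fixed reduced scheme, flat and of finite type over $\Z[1/p]$ \cite{DHKM}. Its fibers are reduced for almost all $\ell$.

We may therefore assume that $\bs$ is big and that $R_v/\varpi$ is reduced for all $v\in S$.

\subsection{Creation of two Steinberg places}
Choose places $v_1,v_2\notin S$ which split completely in $F(\bs,\mu_\ell)$. Then $q_{v_1}>\ell$ is large. Apply Proposition \ref{prop-cong} with $V=\{v_1,v_2\}$. We have $n(\sigma,\st)=n(\sigma,\mathbf1)\ge2$. So there is a lift $\rho$, regular at $v_1$ and $v_2$, with $n(\rho,\st)\ge2$. By Lemma \ref{lem-local}(2) and the choice of $e$, we get $m(\rho)\ge2$.

\subsection{Removal of the ramification}
For each $v\in S$, choose a finite Galois extension of $F_v$ which contains $\mu_\ell$, and over which $\bs$ is trivial and $\rho$ is unipotent. It exists by Grothendieck's monodromy theorem, and it is solvable.

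By the Grunwald--Wang theorem in prime degree \cite[IX.2]{NSW}, there is a tower $F=F_0\subset\dots\subset F_t=F'$ of cyclic extensions of prime degree with the following properties:
\begin{itemize}
\item at all places above $S$, the completions of $F'$ are the chosen extensions;
\item $v_1$ and $v_2$ split completely;
\item a finite set of places, whose Frobenius elements meet all conjugacy classes of $\Gal(F(\bs,\mu_\ell)/F)$, splits completely.
\end{itemize}
By the last property, $F'$ is linearly disjoint from $F(\bs,\mu_\ell)$. So $\bs|_{\Gamma_{F'}}$ is still big. Applying Proposition \ref{prop-bc}(2) at each step, we get $m(\rho|_{\Gamma_{F'}})\ge2$.

Let $V'$ be the set of places of $F'$ above $S\cup\{v_1,v_2\}$. At these places $\bs$ is trivial, the residue cardinality is $1$ modulo $\ell$, and $\rho$ is unipotent. Outside $V'$, the parameter $\rho$ is unramified. Corollary \ref{cor-unip} over $F'$, together with Proposition \ref{prop-bc}(1), gives $m(\rho|_{\Gamma_{F'}})\le1$. This contradiction proves Theorem \ref{thm-main}. \qed

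\appendix
\section{Cycles on the scheme of tame parameters}

We prove Proposition \ref{prop-tame}. Write $q=q_v$, and choose $q^{1/2}\equiv1\pmod\ell$. Let
$$\cX=\{(\Phi,\Sigma)\in\hG\times\hG:\ \Phi\Sigma\Phi^{-1}=\Sigma^q\},$$
a scheme over $\cO$ whose completion at $(1,1)\in\cX(k)$ is $R_v$. For a conjugacy class $O$, the locus $\cX_O\subset\cX_E$ where $\Sigma\in O$ is empty or smooth of pure dimension $d$. Only finitely many of these loci are non-empty.

As $\ell$ is large, the following facts hold. The exponential of nilpotent elements is defined over $\cO$. Nilpotent orbits have the same weighted Dynkin diagrams and dimensions in both characteristics, and centralizers are smooth. The group $\hG$ has maps $\lambda,\epsilon$ over $\cO$ as in the proof of Lemma \ref{lem-Rodier}.

\subsection{The components}
Write $s=s_J$, $\hL=\hL_J$ and $\hU=\hU_J$. Let $O$ be the class of $su$. Let $h\in X_*(\hT)$ be the Dynkin cocharacter of $u$ in $\hL$, and let $\mathfrak l_2$ be its weight $2$ space in $\mathrm{Lie}\,\hL$. Put $\mu=h+b\mu_J$ with $b\gg0$. Let $\widehat Q$ be the parabolic subgroup contracted by $\mu$. Its Levi subgroup is $Z_{\hL}(h)$.

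The preimage of $\cX_O$ in $\Spec R_v[1/\ell]$ is regular. To prove that there is one component of type $O$, it suffices to show that this preimage is connected. It contains the irreducible family of pairs
\begin{equation}\label{eq-standard}
(h(q^{1/2}),\ s\exp N),\qquad N\equiv0,\quad N\text{ in the open }Z_{\hL}(h)\text{-orbit of }\mathfrak l_2.
\end{equation}

Let $(\Phi,\Sigma)$ be any of its closed points. Conjugation by $\hG(\overline\Z_\ell)$ preserves connected components. So by the Iwasawa decomposition we may assume that
$$(\Phi,\Sigma)=x\,\big(h(q^{1/2})y,\ s\exp N\big)\,x^{-1}.$$
Here $x$ lies in the unipotent radical of $\widehat Q$, the element $N$ lies in the open orbit of $\mathfrak l_2$, and $y\in Z_{\hL}(N)\subset\widehat Q$. These three elements need not be integral. However the Levi component of $y$ is congruent to $1$, because that of $\Phi$ is.

Conjugation by $\mu(t)$, for $0<|t|\le1$, gives a connected family of pairs congruent to $(1,1)$. Taking $t$ small, we may assume that $x\equiv y\equiv1$ and $N\equiv0$. Now replace $x$ and $y$ by $\epsilon(t\lambda(x))$ and $\epsilon(t\lambda(y))$, for $|t|\le1$. The second element still centralizes $s\exp N$, so this family stays in $\cX_O$. At $t=0$ we reach (\ref{eq-standard}). This proves the existence and uniqueness of $C_O$.

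The inequality $\rk(\Ad\Sigma-1)\le\dim O$ is a closed condition, so it holds on $C_O$. Let $A$ be the completed local ring of $\mathfrak l_2\times\hU$ over $\cO$ at the origin of the special fiber, with universal point $(N,y)$. Put $\Sigma=s\exp(N)y$. On each graded piece of $\hU$, the element $s$ acts by a non-trivial $\ell$-th root of unity. So $\Sigma=x\,s\exp(N)\,x^{-1}$ for a unique $x\in\hU(A[1/\ell])$. The denominators of $x$ divide a power of $\zeta-1$ whose exponent depends only on the root system.

We have $h(q^{1/2})\equiv1$ modulo $(\zeta-1)^{\ell-1}$, and $\ell$ is large. So $\Phi=x\,h(q^{1/2})\,x^{-1}$ lies in $\hG(A)$ and is congruent to $1$. We obtain a map $\Spec A\to C_O$. At the generic point of $\Spec A/\varpi$, the element $\Sigma=\exp(N)y$ lies in the class induced from that of $u$, in the sense of Lusztig and Spaltenstein. This class has dimension $\dim(\hL\cdot u)+2\dim\hU=\dim O$. This proves (1).

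Suppose that $O$ is unipotent, and let $O_k$ be the class with the same diagram in characteristic $\ell$. We have just seen that $\overline C_O$ has a point with $\Sigma\in O_k$. On the other hand, $\Sigma$ maps $C_O$ into the closed subset $\hG\cdot\exp(\hg_{\ge2})$, whose special fiber is the closure of $O_k$. In a linear relation among the $\overline C_O$, take a class $O$ of maximal dimension with non-zero coefficient. A component of $\overline C_O$ through the above point occurs in no other term. This proves (2).

\subsection{The relation between the cycles}
For $t\in\{s,1\}$, put $Z_t=\hG\times^{\widehat P_J}t\hU$. It is smooth over $\cO$ and proper over $\hG$. Since $t^q=t$, the $q$-th power defines an endomorphism $[q]$ of $Z_t$. Let $\widetilde\cX_t$ be the preimage of the diagonal under
$$\hG\times Z_t\to Z_t\times Z_t,\qquad(\Phi,x)\mapsto(\Phi x,[q]x).$$
It is proper over $\cX$. Take the refined Gysin pullback of the fundamental class, and push it forward to $\cX_E$. We get a class $Y_t$ of dimension $d=\dim\cX_E$, which is therefore a well defined cycle. Gysin maps and proper direct images commute with specialization \cite[\S20.3]{Fu}. The two diagrams agree modulo $\varpi$. Hence $Y_s$ and $Y_1$ have the same reduction.

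Over $E$, the variety $Z_s$ is the conjugacy class $O$ of $s$, and $[q]$ is the identity. So $\widetilde\cX_s=\cX_O$ is smooth of the expected dimension. Thus $Y_s$ restricts to $C_{s_J}$ on $\Spec R_v$.

Over $E$, the logarithm identifies $Z_1$ with the cotangent bundle of $\cP=\hG/\widehat P_J$, and $[q]$ with multiplication by $q$. Let $O$ be the class of $\exp N$. Let $\cP_N\subset\cP$ be the variety of parabolic subgroups whose nilradical contains $N$. We claim that the multiplicity of $C_O$ in $Y_1$ is the Euler characteristic
$$a_J(O)=\chi(\cP_N).$$

Consider the points $(\Phi,\exp N)$ with $\Phi=h(q^{1/2})y$, where $y$ has finite order in the identity component of the centralizer of $(h,N)$. By (\ref{eq-standard}), their conjugates are dense in the component of $\cX_E$ which gives rise to $C_O$. At such a point $\Phi$ is semisimple. By the representation theory of $\mathfrak{sl}_2$, the orbit of $N$ under the centralizer of $\Phi$ is open in $\hg^{\Phi=q}$. The fiber of $\widetilde\cX_1\to\cX$ at this point is the fiber at $N$ of the equivariant map
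$$(T^*\cP)^{q^{-1}\Phi}\to\hg^{\Phi=q}.$$
The source is smooth and we are in characteristic zero. So the fiber is smooth. It is the fixed locus $\cP_N^\Phi$.

By generic flatness, $\widetilde\cX_1\to\cX$ is then smooth over a smooth dense open subset of the component. There the excess intersection formula \cite[\S6.3]{Fu} applies. The excess bundle has class $[T_{\widetilde\cX_1}]-[\hg]$, and on a fiber this is the class of the tangent bundle of the fiber. So the multiplicity is $\chi(\cP_N^\Phi)$. It equals $\chi(\cP_N)$, because $\Phi$ lies in a torus which acts on $\cP_N$. This proves the claim, and with it the first two formulas of (3).

Let $\mathcal B_N$ be the Springer fiber of $N$. By \cite[\S2]{BM}, the number $\chi(\cP_N)$ is the multiplicity of the sign character of $W_J$ in $H^*(\mathcal B_N)$. We also have $\sum_J(-1)^{|J|}\Ind_{W_J}^W\mathrm{sgn}=\mathbf1$. Hence
$$\sum_J(-1)^{|J|}a_J(O)=\dim H^*(\mathcal B_N)^W=1.$$
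This completes the proof. \qed

\begin{thebibliography}{DHKM}

\bibitem[AGK+]{AGK} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BR]{BR} P. Bardsley, R. Richardson, \emph{\'Etale slices for algebraic transformation groups in characteristic $p$}, Proc. London Math. Soc. 51 (1985).

\bibitem[BCHN]{BCHN} D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, \emph{Coherent Springer theory and the categorical Deligne--Langlands correspondence}, Invent. Math. 235 (2024).

\bibitem[BHT]{BHT} R. Beuzart-Plessis, M. Harris, J. Thorne, \emph{Inductive construction of Langlands global and local correspondences}, preprint, 2025.

\bibitem[Bl]{Bl} D. Blasius, \emph{On multiplicities for $\mathrm{SL}(n)$}, Israel J. Math. 88 (1994).

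\bibitem[BHKT]{BHKT} G. B\"ockle, M. Harris, C. Khare, J. Thorne, \emph{$\widehat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. 223 (2019).

\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem[BM]{BM} W. Borho, R. MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque 101--102 (1983).

\bibitem[CF]{CF} S. Cotner, T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals I, II}, arXiv:2609.16381 and arXiv:2609.16387.

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Moduli of Langlands parameters}, arXiv:2009.06708.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[DL]{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

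\bibitem[Di]{Di} F. Diamond, \emph{The Taylor--Wiles construction and multiplicity one}, Invent. Math. 128 (1997).

\bibitem[Et]{Et} A. Eteve, PhD thesis, 2023.

\bibitem[EX]{EX} A. Eteve, C. Xue, \emph{Nearby cycles commute with proper direct image on stacks of shtukas}, arXiv preprint, 2024.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GLR]{GLR} D. Gaitsgory, V. Lafforgue, S. Raskin, \emph{The unramified Arthur--Ramanujan conjecture}, arXiv:2612.29494.

\bibitem[GR]{GR} D. Gaitsgory, S. Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

\bibitem[GL]{GL} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem[Ha]{Ha} M. Harris, \emph{Incorrigible representations}, arXiv:1811.05050.

\bibitem[Ka]{Ka} S. Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo 28 (1981).

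\bibitem[Ki]{Ki} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[Ko1]{Ko1} R. Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compositio Math. 60 (1986).

\bibitem[Ko2]{Ko2} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).

\bibitem[La]{La} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).

\bibitem[LL]{LL} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[VL]{VL} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[LH]{LH} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).

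\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[OAI]{OAI} OpenAI, \emph{Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint, 2026.

\bibitem[Ra]{Ra} C. S. Rajan, \emph{On Langlands functoriality -- reduction to the semistable case}, arXiv:math/0209317.

\bibitem[Ro]{Ro} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466, Springer, 1975.

\bibitem[Sa]{Sa} A. Salmon, \emph{Unipotent nearby cycles and the cohomology of shtukas}, arXiv:2106.04768.

\bibitem[Sh]{Sh} J. Shotton, \emph{The Breuil--M\'ezard conjecture when $l\ne p$}, Duke Math. J. 167 (2018).

\bibitem[SW]{SW} C. Skinner, A. Wiles, \emph{Base change and a problem of Serre}, Duke Math. J. 107 (2001).

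\bibitem[Ta]{Ta} R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations II}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Zhu]{Zhu} X. Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

\end{thebibliography}
\end{document}
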